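\documentclass[12pt]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PE{\mathbb{P}E}
\def\SL{\mathrm{SL}(2,\R)}
\def\sG{\mathcal{G}}
\def\sN{\mathcal{N}}
\def\sO{\mathcal{O}}
\def\sP{\mathcal{P}}
\def\sQ{\mathcal{Q}}
\def\sS{\mathcal{S}}
\def\sU{\mathcal{U}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Nearly quadratic growth of periodic billiard paths]{Stretching limits and periodic billiard paths:\\
Nearly quadratic growth in generic polygons and polyhedra}
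\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Masur proved that the number of families of periodic billiard paths in a rational polygon grows quadratically with length. We show that a Baire generic polygon with any given number of sides attains this rate up to a logarithm. For every $\epsilon>0$ there are arbitrarily large $L$ for which it has more than $L^2/(\log L)^{1+\epsilon}$ families of length less than $L$. The paths we count are stable, and each of them is nearly equidistributed in phase space. The same holds for closed geodesics on a generic flat cone sphere, and so on a generic convex polyhedron. The proof applies the Teichm\"uller flow to perturbations of the angles of a rational polygon.
\end{abstract}
\maketitle

\section*{Introduction}

A {\em cone sphere} is a sphere glued edge to edge from finitely many Euclidean triangles. The vertices are its {\em cone points}. The boundary of a convex polyhedron is an example. So is the double of a polygon, whose geodesics are the billiard paths in the polygon. For $k\geq 3$, let $\sP_k$ be the space of simple $k$-gons and let $\sS_k$ be the space of cone spheres with $k$ cone points. The edge lengths of a triangulation give local coordinates on either space. We identify a polygon with its double, which changes the counts below only by bounded factors.

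Our closed geodesics avoid the cone points and are traversed once. Each lies in a {\em family} of parallel closed geodesics, namely those freely homotopic to it in the complement of the cone points. A closed geodesic is {\em stable} if it is null-homologous in that complement. Its holonomy is then a translation for every choice of metric, so it survives all small changes of the metric. Let $\Per(P,L)$ be the number of families of stable closed geodesics on $P$ of length less than $L$.

\begin{theorem}[Growth Theorem]\label{thm:main}
Let $k\geq 3$. Every $P$ in a dense $G_\delta$ subset of $\sP_k$, and every $P$ in a dense $G_\delta$ subset of $\sS_k$, satisfies
$$\limsup_{L\to\infty}\ \frac{(\log L)^{1+\epsilon}}{L^2}\,\Per(P,L)=\infty\qquad\text{for all $\epsilon>0$.}$$
More precisely, there are lengths $L_j\to\infty$ and sets $\sG_j$ of stable closed geodesics on $P$ with the following properties.
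\begin{enumerate}
\item The members of $\sG_j$ lie in distinct families and have length less than $L_j$.
\item $\#\sG_j> L_j^2/(\log L_j)^{1+1/j}$.
\item For any choice of one geodesic from each $\sG_j$, the resulting sequence equidistributes in the unit tangent bundle with respect to Liouville measure.
\end{enumerate}
\end{theorem}

By Alexandrov's theorem, the intrinsic metrics of convex polyhedra with $k$ vertices (doubled polygons included) form an open subset of $\sS_k$. So the theorem covers these as well.

\section*{Annotated Table of Contents}

From \S\ref{sect:dense} on, each section states its results first and proves them afterwards.

\begin{itemize}
\item[\S\ref{sect:motivation}:] \textsc{Connections and motivation}\\
We compare the Growth Theorem with earlier work and describe the idea of the proof.

\item[\S\ref{sect:background}:] \textsc{Half-translation surfaces}\\
We fix a class of strata and list the published theorems we use.

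\item[\S\ref{sect:dense}:] \textsc{Unfoldings with dense orbit}\\
We find a dense set of rational polygons and cone spheres whose unfoldings have dense $\SL$-orbit in such a stratum.

\item[\S\ref{sect:bendings}:] \textsc{Bendings}\\
A bending records the first order effect of a change of angles on nearly horizontal paths. We compute the limit of a bending under shearing along cylinders.

\item[\S\ref{sect:model}:] \textsc{The model surface}\\
We build a surface on which a suitable bending creates a null-homologous closed geodesic.

\item[\S\ref{sect:reaching}:] \textsc{Reaching the model}\\
In almost every direction, stretching drives any change of the angles of one of our unfoldings to a suitable bending of the model.

\item[\S\ref{sect:counting}:] \textsc{Counting closed geodesics}\\
We pull the closed geodesic back from the limit, count the results as the direction varies, and prove Theorem \ref{thm:main}.
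\end{itemize}

\section{Connections and motivation}\label{sect:motivation}

When all angles of a polygon are rational multiples of $\pi$, the number of families of periodic paths of length less than $L$ lies between two multiples of $L^2$ for large $L$ \cite{Ma1,Ma2}. For a general polygon, Katok proved that this number grows subexponentially \cite{Ka}. The problem of finding its true growth is discussed in Gutkin's survey \cite{Gu}.

Lower bounds in the irrational case have come from explicit constructions. Stable paths in obtuse triangles were built in \cite{VGS}, \cite{Sc} and \cite{HS}. Hooper \cite{H1} found, for each $j$, open sets of polygons in which the count grows faster than $L(\log L)^j$. This is the best published rate we know of for polygons whose angles satisfy no rational relation beyond their sum. Irrational right triangles have a dense set of periodic paths \cite{Tb}. However, no periodic path in a right triangle is stable \cite{H2}, so Theorem \ref{thm:main} cannot hold for all polygons. A recent preprint of Forni \cite{Fo2} gives an argument by contradiction that every flat cone surface has at least one closed geodesic. It states no growth rate, and we do not use it. For polyhedra, recall that a generic convex polyhedron has no simple closed geodesic at all \cite{Ga}.

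Approximation by rational polygons is a standard way to prove generic statements \cite{KMS}. It does not transfer Masur's bound, because a periodic path that is not stable is destroyed by a generic change of the angles. The paths we count are created by the change of angles.

Our starting point is a proposal in \cite[\S 1]{H3}: study the unfoldings of irrational polygons by stretching them with divergent linear maps and taking limits. Suppose that we change the angles of a rational polygon slightly, and then contract its unfolding horizontally and expand it vertically. At the right scale, the small rotations in the holonomy converge to vertical shears. (A related degeneration to Heisenberg geometry appears in \cite{Fo2}.) In the limit, a horizontal cylinder is bent along a parabola. If its boundary is glued to itself by a half-turn, a geodesic can wind many times around the cylinder, cross the boundary, and unwind the same number of times. We use dynamics on moduli space to show that this configuration occurs in almost every direction and at many scales. One closed geodesic of length $L$ accounts for a set of directions of measure about $L^{-2}$, and this gives the count.

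The bound we obtain holds along a sequence of lengths, and genericity is topological. We make no claim about all large $L$ or about Lebesgue almost every polygon. We also do not decide Conjecture 1.6 of \cite{HS}, the application envisaged in \cite{H3}.

\section{Half-translation surfaces}\label{sect:background}

A {\em half-translation surface} $Q$ is a closed surface with charts, away from a finite set $\Sigma$ of cone points, whose transition maps have the form $z\mapsto\pm z+c$. Write $Q^\circ=Q\smallsetminus\Sigma$. The double cover $S$ on which the signs become trivial is a translation surface, with a holomorphic $1$-form $\omega$.

We consider lists of odd integers $d_1,\dots,d_m$, with $m\geq4$ even, such that
\begin{equation}\label{eq:d}
d_i\geq m+9\ \text{ for all $i$},\qquad d_1\equiv m+5 \pmod 4,\qquad d_1\neq d_i\equiv 1\pmod 4\ \text{ for $i\geq2$}.
\end{equation}
Let $\sQ$ be the stratum of unit area half-translation surfaces with cone angles $\pi d_1,\dots,\pi d_m$. Surfaces of other areas are rescaled without comment. The genus is at least $5$. In such genera, a stratum whose zeros all have odd order is connected unless the orders are $(a,a,b,b)$ \cite{La}. So $\sQ$ is connected. Its Masur--Veech probability measure $\mu$ is ergodic \cite{Ve} for the flow
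$$g_t=\begin{pmatrix}e^{-t}&0\\0&e^{t}\end{pmatrix}.$$
We write $\rho_\theta$ for rotation by $\theta$. Near orbifold points, all local constructions are made in charts of marked surfaces.

The automorphisms of $S$ preserving $\pm\omega$ fix the first zero, so they form a cyclic group with just one involution. Thus $Q\mapsto S$ identifies $\sQ$ with an affine invariant submanifold of a stratum of translation surfaces. Since the involution fixes every zero, period coordinates on $\sQ$ take values in the anti-invariant part $H^-$ of $H^1(S;\C)$. We use the following results.

\begin{enumerate}
\item[(F1)] \cite{EMM} Every $\SL$-orbit closure is an affine invariant submanifold. Up to scaling, it is locally a finite union of complex linear subspaces defined by real equations. There are countably many such submanifolds, and every closed invariant set is a finite union of them.
\item[(F2)] \cite[Theorem 1.5]{Wr}, \cite[Theorem 1.6]{Fi} Let $T$ be the image in $H^1(S;\C)$ of the tangent space to an affine invariant submanifold. The distinct Galois conjugates of $T$ are linearly independent flat subbundles. At each point of the submanifold, each of them is the sum of its intersections with $H^{1,0}$ and $H^{0,1}$.
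\item[(F3)] \cite[Theorem 1.1]{CE} If $Q$ has dense orbit in $\sQ$, then for almost every $\theta$ the ray $g_t\rho_\theta Q$, $t\geq0$, equidistributes with respect to $\mu$.
\item[(F4)] \cite[Corollary 2.2]{Fo1} The second Kontsevich--Zorich exponent $\chi$ of $\mu$ is less than $1$. So for almost every $Q$, each class in $H^1(S;\R)$ is a multiple of $[dx]$ plus a class whose Hodge norm on $g_tS$ has exponential growth rate at most $\chi$.
\item[(F5)] \cite{KMS} On a closed connected translation surface with finitely many marked points, the flow in almost every direction has no saddle connection, and is minimal and uniquely ergodic.
\item[(F6)] \cite{EM} For each $R$, the number of cylinders on $Q$ of circumference at most $R$ is a $\mu$-integrable function of $Q$.
\end{enumerate}

\section{Unfoldings with dense orbit}\label{sect:dense}

A cone sphere with angles $2\pi\alpha_1,\dots,2\pi\alpha_k$ has $\sum\alpha_i=k-2$, and its metric can be written as $|c\prod(z-z_i)^{\alpha_i-1}dz|$ \cite{Ty}. Suppose that $\alpha_i=p_i/N$, where $N\geq8$ is a power of two and $p_1$ is odd. The unfolding is the translation surface
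$$S:\ w^N=\prod(z-z_i)^{p_i},\qquad \omega=\frac{c\,w\,dz}{\prod(z-z_i)}.$$
We call its quotient by $w\mapsto-w$ the {\em half-unfolding}.

\begin{proposition}\label{prop:dense}
Let $\sO$ be a non-empty open subset of $\sP_k$ or $\sS_k$. For every sufficiently large power of two $N$, there is a $P_0\in\sO$ as above whose half-unfolding has dense $\SL$-orbit in a stratum satisfying \eqref{eq:d}.
\end{proposition}

The proof follows the method of Mirzakhani and Wright \cite{MW}, with angles chosen to make the arithmetic easy. See \cite{AA} for recent results on orbit closures of such covers.

\subsection{Choosing the angles}
The angle vectors $\alpha$ occurring in $\sO$ form an open subset of the hyperplane $\sum\alpha_i=k-2$. For cone spheres, vary the exponents in the formula above. For polygons, turn the sides and adjust the lengths of two non-parallel sides. So we can choose such a vector of the form $(n_i/q)$, with $n_i\in\Z$ and $q\equiv2\pmod4$.

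If $k$ is even, put $m=k$ and $d_i=p_i$. If $k$ is odd, put $m=k+1$, $d_i=p_i$ for $i<k$, and $d_k=d_{k+1}=p_k/2$. Choose $p_2,\dots,p_k$ within bounded distance of $Nn_i/q$ so that $d_i\equiv1\pmod4$ for $i\geq2$. Define $p_1$ by $\sum p_i=(k-2)N$. Then $d_1\equiv1-m\equiv m+5\pmod 4$. Changing $p_2$ by a bounded multiple of $4$ makes $d_1$ different from the other $d_i$. For large $N$, the vector $\alpha=(p_i/N)$ occurs in $\sO$, condition \eqref{eq:d} holds, and
\begin{equation}\label{eq:approx}
|q\alpha_i-n_i|<\alpha_i\quad\text{for all $i$}.
\end{equation}
The half-unfolding has cone angles $\pi d_1,\dots,\pi d_m$.

\subsection{The orbit closure}
\begin{proof}[Proof of Proposition \ref{prop:dense}]
Let $\zeta=e^{2\pi i/N}$, and let $H_a\subset H^1(S;\C)$ be the $\zeta^a$-eigenspace of the deck transformation $w\mapsto\zeta w$. Then $H^-$ is the direct sum of the $H_a$ with $a\in(\Z/N)^\times$. Each of these has dimension $k-2$, because no $a\alpha_i$ is an integer.

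A class in $H_1$ near $[\omega]$ deforms the triangles of $S$ equivariantly, and so gives a cone sphere with the same angles. Polygons with fixed side directions are parametrized linearly by their side lengths. They fill an open set in a real subspace of $H_1$ of dimension $k-2$. This subspace meets its product with $i$ trivially, since the period of each side stays in a fixed real line. So it spans $H_1$ over $\C$.

In either case, (F1) lets us choose $P_0\in\sO$ so that $[\omega]$ avoids every local branch of an affine invariant submanifold that does not contain $H_1$. The tangent space $T\subset H^-$ to the orbit closure then contains $H_1$. It is defined over $\R$, so it also contains $H_{-1}$.

An automorphism of $\C$ sending $\zeta$ to $\zeta^a$ sends $H_1$ to $H_a$. So every $H_a\subset H^-$ lies in a Galois conjugate of $T$. By the independence in (F2), $T=\bigoplus_{a\in G}H_a$ for a subgroup $G$ of $(\Z/N)^\times$ containing $-1$, and the conjugates correspond to the cosets of $G$. Distinct conjugates are orthogonal for the cup product, which pairs $H_a$ only with $H_{-a}$.

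Consider the meromorphic function $F=w^q\prod(z-z_i)^{-n_i}$ on $S$. It is finite and non-zero above $\infty$. By \eqref{eq:approx}, both forms $\omega_\pm=F^{\pm1}\omega$ are holomorphic. They lie in $H_{1\pm q}$. By (F2), we can extend $\omega_+$ to holomorphic forms $\omega_+(t)$ on $g_tS$ whose classes stay in one conjugate of $T$. The Ahlfors--Rauch variational formula (see \cite[\S2]{Fo1} or \cite{MW}) gives, with a universal constant $c_0\ne0$,
$$\frac{d}{dt}\Big|_{t=0}\,[\omega_+(t)]\cup[\omega_-]=c_0\int_S\omega_+\omega_-\frac{\bar\omega}{\omega}=c_0\int_S\omega\wedge\bar\omega\neq0.$$
So $\omega_+$ and $\omega_-$ lie in the same conjugate, and $(1+q)(1-q)^{-1}\in G$. This element is congruent to $5$ modulo $8$, so together with $-1$ it generates $(\Z/N)^\times$. Hence $T=H^-$. The orbit closure has interior, and by ergodicity it is all of $\sQ$.
\end{proof}

\section{Bendings}\label{sect:bendings}

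Let $Q\in\sQ$. Let $\tilde Q$ be the metric completion of the universal cover of $Q^\circ$, and call the added points {\em vertices}. Let $(x,y):\tilde Q\to\R^2$ be a developing map. A deck transformation $\gamma$ acts in these coordinates with derivative $\sgn(\gamma)=\pm1$.

\begin{definition}
A {\em bending} of $Q$ is a real function $\Psi$ on the vertices of $\tilde Q$ such that, for each deck transformation $\gamma$, there are constants $\phi(\gamma)$ and $\beta(\gamma)$ with
\begin{equation}\label{eq:bending}
\Psi\circ\gamma=\sgn(\gamma)\big(\Psi+\phi(\gamma)\,x\big)+\beta(\gamma).
\end{equation}
Bendings which differ by an affine function of $x$ are identified. They form a vector space $E(Q)$.
\end{definition}

If the sign of the developing map is changed, we change the sign of $\Psi$ too. The map $\phi$ is a homomorphism. We call $\phi\in H^1(Q^\circ;\R)$ the {\em class} of the bending, and its values on small loops around the cone points the {\em residues}.

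The example to keep in mind comes from a smooth family of Euclidean cone metrics starting at $Q$, with developing maps $z_s$. Then $\Psi=\frac{d}{ds}\im z_s|_{s=0}$ is a bending, and $\phi(\gamma)$ is the derivative of the rotation angle of the holonomy of $\gamma$. The residues are the derivatives of the cone angles.

Let $B\subset\SL$ be the group of maps $b(x,y)=(\kappa x,\ \kappa'x+y/\kappa)$. It contains the $g_t$. It acts on the space $E$ of pairs $(Q,\Psi)$ by $b(Q,\Psi)=(bQ,\kappa\Psi)$, and this action preserves the class. A sequence converges in $E$ if, for suitable markings and representatives, the functions $x$, $y$ and $\Psi$ converge at every vertex. Let $\PE$ be the space of pairs $(Q,[\Psi])$, where $\Psi\neq0$ is taken up to real scalars.

\begin{lemma}\label{lem:norm}
The projection $\PE\to\sQ$ is proper. There is a continuous family of norms on the spaces $E(Q)$ such that $\|g_t\Psi\|\leq e^{4|t|}\|\Psi\|$ for all $t\in\R$.
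\end{lemma}

The second result of this section computes a limit. Let $C_1,\dots,C_r$ be horizontal cylinders on $Q$, and let $Y$ be the complement of their closures. Put $h_T(x,y)=(x-Ty,y)$. We call the collection {\em good} if both of the following hold.
\begin{enumerate}
\item[(a)] There are times $T_n\to\infty$ with $h_{T_n}Q\to Q$ and $h_{T_n}C_i\to C_i$ for each $i$.
\item[(b)] Either $Y$ is empty, or it contains no horizontal saddle connection and the horizontal flow on its preimage in $S$ is minimal and uniquely ergodic.
\end{enumerate}
These conditions are unchanged by elements of $\SL$ preserving the horizontal direction. So they make sense for parallel cylinders in any direction.

Let $\gamma_i$ be the core curve of $C_i$, oriented by increasing $x$, and let $\ell_i$ be its length. Given a class $\phi$, define a $1$-form $\eta$ on $Q$ and functions $G$ and $\Psi'$ on $\tilde Q$ by
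\begin{equation}\label{eq:eta}
\eta=\sum_i\frac{\phi(\gamma_i)}{\ell_i}\,dy|_{C_i},\qquad dG=\eta,\qquad d\Psi'=G\,dy.
\end{equation}
The form $\eta$ does not depend on the signs of the charts. Both $\eta$ and $G\,dy$ are closed, since their coefficients are locally functions of $y$. Let $J(x,y)=(y,-x)$. Since $y$ is the horizontal coordinate on $JQ$, the function $\Psi'$ is a bending of $JQ$ with class $[\eta]$.

\begin{lemma}[Twisting Lemma]\label{lem:twist}
Let $C_1,\dots,C_r$ be a good collection of horizontal cylinders on $Q$, and let $\Psi\in E(Q)$ have class $\phi$. If $[\eta]\neq0$, then $(JQ,[\Psi'])$ lies in the closure of the $B$-orbit of $(Q,[\Psi])$.
\end{lemma}

The lemma applies to good collections in any non-vertical direction, since $B$ can make that direction horizontal. In the conclusion, $JQ$ may be replaced by any $\SL$-image of $Q$ on which the cylinders are vertical, since these images form one $B$-orbit.

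\subsection{Norms}
Fix a triangulation of $Q$ by saddle connections, and extend $\Psi$ affinely over the triangles of $\tilde Q$. Equation \eqref{eq:bending} then holds everywhere. The function $\partial_y\Psi$ is invariant under deck transformations, and $f=\partial_x\Psi$ satisfies
$$f\circ\gamma=f+\phi(\gamma).$$
A segment of length $\ell$ meets $O(\ell+1)$ triangles, because it subtends an angle less than $\pi$ at each vertex it passes. So $f$ varies by $O(\ell+1)$ along it.

\begin{proof}[Proof of Lemma \ref{lem:norm}]
The values of $\partial_y\Psi$ and the jumps of $f$ across edges are finitely many numbers which determine the bending. Locally they embed $E$ as a closed, fiberwise linear subset of a trivial vector bundle. This gives properness, and a partition of unity gives a continuous norm $\|\cdot\|_0$.

Suppose that $Q$ and $g_tQ$ lie in a fixed compact set. The edges of the triangulation of $g_tQ$ have length $O(e^{|t|})$ on $Q$. Along the edges of two adjacent triangles, $f$ therefore varies by $O(e^{|t|})\|\Psi\|_0$. So a suitable representative of $\Psi$ is $O(e^{2|t|})\|\Psi\|_0$ at their four vertices, and $\|g_t\Psi\|_0=O(e^{3|t|})\|\Psi\|_0$. Exhausting $\sQ$ by compact sets, we find a continuous function $v\geq1$ with
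$$\|g_t\Psi\|_0\leq v(Q)\,v(g_tQ)\,e^{3|t|}\|\Psi\|_0$$
for all $Q$ and $t$. Put $\|\Psi\|=\sup_t e^{-4|t|}\|g_t\Psi\|_0/v(g_tQ)$. The terms with $|t|$ large are small, locally uniformly in $Q$, so this norm is continuous. It clearly satisfies the required inequality.
\end{proof}

\subsection{Proof of the Twisting Lemma}
We write $\Delta$ for the increment of a function along a segment. We first claim that along segments in $\bar Y$ whose lengths tend to infinity and whose slopes tend to zero,
\begin{equation}\label{eq:sublinear}
\Delta f=o(\text{length}).
\end{equation}

For a horizontal segment, $\Delta f$ is, up to a bounded error, a Birkhoff sum of a step function over a minimal uniquely ergodic interval exchange. So $\Delta f/\text{length}$ converges uniformly to a constant. The involution of $S$ reverses the flow and preserves $\phi$, so the constant is zero. Hence for each $\epsilon>0$, horizontal segments of length $\ell$ satisfy $|\Delta f|\leq\epsilon\ell+O_\epsilon(1)$.

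Now cut the given segments into blocks of a fixed length $\ell$. Any sequence of blocks with slopes tending to zero subconverges to a horizontal path in $\bar Y$. The saddle connections in this path lie in $\partial Y$, and consecutive ones meet at a corner of $Y$ of angle $\pi$. The path cannot go all the way around a component of $\partial Y$, since $Y$ would then contain closed leaves. So the number of its pieces is bounded independently of $\ell$. Therefore $|\Delta f|\leq\epsilon\ell+O_\epsilon(1)$ on every block of small enough slope. Taking $\ell$ large proves \eqref{eq:sublinear}.

Let $T=T_n$, and let $x'=x-Ty$ be the horizontal coordinate on $h_TQ$. The map
$$b_T(x,y)=(x/T,\ Ty-x)=(y+x'/T,\ -x')$$
lies in $B$, and $b_TQ\to JQ$ by (a). We show that the bendings $\Psi/T^2$ of $b_TQ$ converge to $\Psi'$.

By (a), a triangulation of $Q$ gives a nearby triangulation of $h_TQ$. Fix a finite edge-connected union $D$ of its lifted triangles. Viewed on $Q$, every subsegment of an edge of $D$ has $\Delta y=O(1)$ and $\Delta x=T\Delta y+O(1)$. The cylinder boundaries therefore cut it into boundedly many pieces. A piece in $C_i$ has $\Delta f=\phi(\gamma_i)\Delta x/\ell_i+O(1)$, and a piece in $\bar Y$ has $\Delta f=o(T)$ by \eqref{eq:sublinear}. So
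$$\Delta f/T=\int\eta+o(1).$$
Turning a corner of a triangle of $D$ changes $f$ by $O(1)$. Normalize $G$ to vanish at a vertex of $D$. After adding a multiple of $x$ to $\Psi$, we have $f/T=G+o(1)$ on all edges of $D$. Along each edge,
$$\frac{\Delta\Psi}{T^2}=\int\frac fT\,\frac{dx}T+O(T^{-2})=\int G\,dy+o(1).$$
The shear $h_T$ changes neither $\eta$ nor $dy$. So by (a) the last integral converges to the increment of $\Psi'$ along the corresponding edge of the limit surface. \qed

\section{The model surface}\label{sect:model}

By \eqref{eq:d}, we can write $d_1=4r_1+m+5$ and $d_i=4r_i+1$ for $i\geq2$, with all $r_i\geq1$. Let $H^r$ denote a word made of $r$ blocks of the form $abab$, each with two new letters. Put
$$U=H^{r_1},\qquad W=(e_2H^{r_2}e_2)\cdots(e_mH^{r_m}e_m).$$
Take a horizontal cylinder $C$ of circumference $\ell$. Divide its two boundary circles into segments, labeled from left to right by the cyclic words
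\begin{equation}\label{eq:words}
\text{top:}\quad\lambda\ U\ \lambda'\ W,\qquad\qquad\text{bottom:}\quad\sigma\ \lambda\ \sigma\ \lambda'.
\end{equation}
Each letter occurs twice. Glue the two copies by a translation if they lie on different circles, and by a half-turn otherwise.

Each junction between letters contributes an angle $\pi$. The gluing of a block $abab$ identifies its five junctions, so inserting a block adds $4\pi$ to a cone angle. The junctions between the two copies of $e_i$ form a cone point of angle $(4r_i+1)\pi$. All remaining junctions are identified with each other: there are $4$ on the bottom, $4r_1+1$ along $U$, and $m$ along $W$. So the surface lies in $\sQ$.

The {\em model} $M$ is a surface of this form in which all lengths are rational before rescaling, $|\lambda|=|\lambda'|$, and $|U|=|W|=|\sigma|$. We place the top copy of $\lambda'$ directly above the bottom copy of $\lambda$. Then the top copy of $\lambda$ is directly above the bottom copy of $\lambda'$. We name some cylinders and curves on $M$.
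\begin{itemize}
\item $Z$ is the vertical cylinder formed by the two rectangles above $\lambda$ and $\lambda'$.
\item $A$ is the cylinder formed by a parallelogram in $C$ joining the two copies of $\lambda$. It is not vertical. We define $A'$ in the same way using $\lambda'$.
\item $u$ is the loop running rightward just above the bottom of $C$, from the midpoint of one copy of $\sigma$, past $\lambda$, to the midpoint of the other. We define $u'$ in the same way using $\lambda'$. So $u+u'$ is homologous to the core of $C$.
\end{itemize}
A bending of $M$ is {\em balanced} if its class satisfies $\phi(u)=\phi(u')\neq0$.

Fix a triangulation $\tau$ of $M$ containing all horizontal saddle connections, and extend bendings affinely over its triangles.

\begin{proposition}[Closing]\label{prop:closing}
Let $\Psi_*$ be a balanced bending of $M$. Put $\Dev_\delta=(x,y+\delta\Psi_*):\tilde M\to\R^2$. There are a real number $\delta\neq0$ and a deck transformation $\gamma$ with the following properties.
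\begin{enumerate}
\item For all $\delta'$ between $0$ and $\delta$ inclusive, $\Dev_{\delta'}$ maps each triangle to a non-degenerate, positively oriented triangle.
\item The element $\gamma$ is trivial in $H_1(M^\circ;\Z)$, and its holonomy on $M$ is a non-zero horizontal translation.
\item Some path from an interior point of an edge to its image under $\gamma$ avoids the vertices, and is mapped homeomorphically by $\Dev_\delta$ onto a non-vertical straight segment.
\end{enumerate}
\end{proposition}

Let $\sU$ be a small neighborhood of $M$ on which $A$ persists. A cylinder on $Q\in\sQ$ is {\em $\sU$-standard} if some element of $\SL$ carries $Q$ into $\sU$ and carries the cylinder to $A$.

\begin{proposition}\label{prop:standard}
For each sufficiently small $\sU$ and almost every $Q\in\sQ$, the following hold.
\begin{enumerate}
\item The cores of the $\sU$-standard cylinders span $H_1(Q^\circ;\R)$.
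\item Each $\sU$-standard cylinder, taken alone, is a good collection.
\end{enumerate}
\end{proposition}

\subsection{A closed geodesic}
\begin{proof}[Proof of Proposition \ref{prop:closing}]
Scale $\Psi_*$, possibly by a negative number, so that $\phi(u)=\phi(u')=\ell$. Let $p\in\tilde M$ be a lift of the midpoint of $\sigma$, developed to the origin. There are two lifts of $C$ adjacent to $p$. We choose the sign of the developing map so that the lift of the loop $u$ starting at $p$ lies in the upper one, $C_+$. Call the lower one $C_-$.

The corresponding deck transformation $u$ maps $C_-$ to $C_+$ and satisfies $x\circ u=\ell/2-x$. Let $\gamma_\pm$ be the deck transformation which preserves $C_\pm$ and increases $x$ by $\ell$. Then
$$\gamma_-=u^{-1}\gamma_+^{-1}u\qquad\text{and}\qquad\phi(\gamma_\pm)=\pm2\ell.$$
By \eqref{eq:bending}, $\gamma_+$ changes $\Psi_*-x^2$ by a constant, and $\gamma_-$ changes $\Psi_*+x^2$ by a constant. Add an affine function of $x$ to $\Psi_*$ so that the first constant is zero and $\Psi_*(p)=0$. Then $\Psi_*=x^2+O(1)$ on $C_+$. On $C_-$, equation \eqref{eq:bending} for $u$ gives
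$$\Psi_*=-\Psi_*\circ u-\ell x+O(1)=-(\ell/2-x)^2-\ell x+O(1)=-x^2+O(1).$$
The linear terms cancel because the bending is balanced. So the second constant is zero as well.

Let $K$ be a positive integer and $\delta>0$. The map $\Dev_\delta$ sends $p$ to the origin. It sends $\gamma_+^Kp$ and $\gamma_-^{-K}p$ to the two points $\pm(K\ell,\ \delta K^2\ell^2)$. Consider the straight segment joining them.

A vertex on the bottom of $C_+$ with $0<x<K\ell$ lies below this segment by
$$\delta\big(x(K\ell-x)-O(1)\big),$$
where the error does not depend on $K$. Both $x$ and $K\ell-x$ are at least $|\sigma|/2$. So for large $K$ this quantity is positive at all such vertices. Fix such a $K$. Then take $\delta$ so small that (1) holds and that the top of $C_+$ stays above the segment. The right half of the segment now lies in $\Dev_\delta(C_+)$ and avoids its vertices. In the same way, the left half lies in $\Dev_\delta(C_-)$.

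This proves (3) for $\gamma=\gamma_+^K\gamma_-^K$, which sends $\gamma_-^{-K}p$ to $\gamma_+^Kp$. This element is a commutator, and on $M$ it translates by $(2K\ell,0)$. So (2) holds.
\end{proof}

\subsection{Standard cylinders span}
\begin{proof}[Proof of Proposition \ref{prop:standard}(1)]
Let $V(Q)$ be the span in question. Standard cylinders remain standard under small perturbations. So the set $\Omega$ where $\dim V$ is maximal is open, and $V$ is locally constant on $\Omega$. The set $\Omega$ is non-empty and $\SL$-invariant. By (F1), its complement is a finite union of immersed submanifolds of real codimension at least two. Hence $\Omega$ has full measure, and its preimage in the universal cover of $\sQ$ is connected. So $V|_\Omega$ extends to a flat subbundle over $\sQ$.

The fiber $V_M$ of this subbundle at $M$ contains the core of $A$, because $\Omega$ meets $\sU$. It suffices to show that $V_M=H_1(M^\circ;\R)$.

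Consider all surfaces given by \eqref{eq:words}, with arbitrary lengths and an arbitrary real twist parameter. They form a contractible family, so we can identify their homology groups. Shearing a cylinder on one of them through a full twist gives a loop in $\sQ$. If $c$ is the core, the monodromy of this loop is $v\mapsto v\pm(v\cdot c)c$. So $V_M$ contains $c$ as soon as it contains a class having non-zero intersection number with $c$. The core of $C$ meets those of $A$ and $A'$ once each. Hence all three lie in $V_M$.

Let $e$ be a letter of $U$ or $W$. Give $\sigma$ and $e$ lengths close to $\ell/2$, and make the other letters short. The gluings of $\sigma$ and of $e$ both have the form $x\mapsto\text{const}-x$ modulo $\ell$. They agree for two values of the twist, which differ by $\ell/2$. For each of these values there is a vertical cylinder whose core crosses $\sigma$ and $e$ once and crosses no other letter. The two cores $c_e^\pm$ have intersection numbers $(1,\pm1)$ with $(\sigma,e)$.

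Each $c_e^\pm$ cuts $C$ into two parts. The bottom copies of $\lambda$ and $\lambda'$ lie in different parts. Their top copies lie in the same part, because the two copies of $e$ both lie in $U$ or both lie in $W$. So $c_e^\pm$ has odd intersection number with exactly one of the cores of $A$ and $A'$. Therefore $c_e^\pm\in V_M$.

Finally, send a homology class to the vector of its intersection numbers with the letters. The kernel of this map is spanned by the core of $C$. The images of the $c_e^\pm$ and of the cores of $A$ and $A'$ span the target. So $V_M$ is everything.
\end{proof}

\subsection{Standard cylinders are good}
\begin{proof}[Proof of Proposition \ref{prop:standard}(2)]
The space of pairs consisting of a surface and a cylinder on it is locally homeomorphic to $\sQ$, and so inherits the measure $\mu$. Shearing the surface in the direction of the cylinder defines a flow on this space. In period coordinates it fixes the holonomy of the core, and acts on each other coordinate by a map of determinant one. So it preserves the measure. By (F6), the invariant set where the circumference is at most $R$ has finite measure. Poincar\'e recurrence gives (a) for almost every pair.

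The standard pairs are covered by countably many $\SL$-translates of $\sU\times\{A\}$. So it remains to prove (b) for $A$ on almost every surface in $\sU$.

Removing $A$ leaves a polygon with two sides parallel to $A$. Its bottom is labeled $\sigma\lambda'\sigma$ and its top is labeled $U\lambda'W$. Measure the widths of the letters transversally to $A$. These widths are positive, and the top and bottom have the same total width. They determine the return map to the sides of the polygon, so they determine whether (b) holds. The vectors of the letters, subject to one linear relation, and the holonomy of the core of $A$ are period coordinates on $\sU$. So it suffices to prove (b) for almost every vector of widths.

Given the widths, draw an auxiliary polygon with bottom $\sigma\lambda'\sigma$, top $U\lambda'W$, and no other sides. Use the widths as horizontal components. Give the first letter of $U$ vertical component $1$, give $e_m$ vertical component $-1$, and make all other letters horizontal. The top then lies strictly above the bottom except at the two ends. Gluing the sides as before gives a closed half-translation surface, whose vertical foliation has the return map in question. Its holonomy double cover is connected, because $\sigma$ is glued by a half-turn.

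The polygons with this side pairing form an open set in the space of side vectors. Apply (F5) to the double cover of each, with the corners marked. By Fubini's theorem, for almost every such polygon the vertical flow on the double cover has no saddle connection, and is minimal and uniquely ergodic. These properties depend only on the widths, so they hold for almost every vector of widths.
\end{proof}

\section{Reaching the model}\label{sect:reaching}

\begin{proposition}\label{prop:typical}
For almost every $Q\in\sQ$ the following holds. If $\Psi\in E(Q)$ has non-zero class, then the closure of the $B$-orbit of $(Q,[\Psi])$ contains a point $(M,[\Psi_*])$ with $\Psi_*$ balanced.
\end{proposition}

Our half-unfoldings form a set of measure zero, so we cannot apply this to them directly. We apply it to their limit points instead. The difficulty is that a limit of bendings may have zero class. The residues prevent this from happening all the time.

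\begin{theorem}\label{thm:reach}
Suppose that the ray $g_tQ_0$, $t\geq0$, equidistributes with respect to $\mu$, and that $\Psi\in E(Q_0)$ has a non-zero residue. Then there are a balanced bending $\Psi_*$ of $M$, a set $\sN\subset\N$ with $\sum_{n\in\sN}1/n=\infty$, and elements $b_n\in B$ with $\|b_n\|\leq\log n$, such that
$$b_ng_n(Q_0,[\Psi])\to(M,[\Psi_*])\qquad\text{as $n\to\infty$ in $\sN$}.$$
\end{theorem}

\subsection{Proofs}
\begin{proof}[Proof of Proposition \ref{prop:typical}]
Take neighborhoods $\sU_j$ shrinking to $M$. Let $Q$ satisfy Proposition \ref{prop:standard} for all $\sU_j$ and have no vertical saddle connection. Let $X\subset\PE$ be the closure of the $B$-orbit of $(Q,[\Psi])$.

Since the class $\phi$ is not zero, it is non-zero on the core of some $\sU_j$-standard cylinder. Apply the Twisting Lemma to this one cylinder. The class $[\eta]$ is a non-zero multiple of intersection with its core. It is not zero, because the cores of $A$ and $C$ meet once. Moreover, for a single cylinder $[\Psi']$ does not depend on $\phi$. So for some $Q_j\in\sU_j$, the set $X$ contains the point obtained by turning $Q_j$ until $A$ is vertical and bending it along $A$ as in \eqref{eq:eta}. This point depends continuously on $Q_j$. Hence $X$ contains the corresponding point for $M$.

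The class of that bending is non-zero on the core of $Z$. Indeed, the cores of $A$ and $Z$ meet, and they cross only letters glued by translations, so all their intersections have the same sign. As $M$ is square-tiled, the cylinders parallel to $Z$ fill $M$, and some shear in their direction acts as a product of Dehn twists. So these cylinders form a good collection. Formula \eqref{eq:eta} now gives a bending $\Psi_*$ of $M$. Its class is represented by a form $\eta$ which is a constant multiple of $dx$ on each vertical cylinder, and a non-zero multiple on $Z$.

We integrate $\eta$ over $u$. The two half-copies of $\sigma$ along $u$ are the same segment of $M$ traversed in opposite directions, so their contributions cancel. Thus $\int_u\eta=\int_\lambda\eta$, and likewise $\int_{u'}\eta=\int_{\lambda'}\eta$. The two rectangles of $Z$ have equal width and are glued by translations. So these integrals are equal and non-zero, and $\Psi_*$ is balanced. By the Twisting Lemma, $(M,[\Psi_*])\in X$.
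\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reach}]
Put $\xi_0=(Q_0,[\Psi])$. Choose $T_j\to\infty$ with $g_{T_j}Q_0$ in a fixed compact set. Let $\nu_j$ be the uniform probability measure on the orbit segment $\{g_t\xi_0:0\leq t\leq T_j\}$. The projections of these measures converge to $\mu$, and $\PE\to\sQ$ is proper. So after passing to a subsequence, $\nu_j$ converges to a $g_t$-invariant probability measure $\nu$ which projects to $\mu$.

By Lemma \ref{lem:norm}, the function $\Lambda(Q,[\Phi])=\log(\|g_1\Phi\|/\|\Phi\|)$ is bounded and continuous on $\PE$. We have
$$\int\Lambda\,d\nu_j=\frac{\log\|g_{T_j}\Psi\|+O(1)}{T_j}.$$
The residues of $g_t\Psi$ do not depend on $t$, and over a compact set they are bounded by a multiple of the norm. So $\|g_{T_j}\Psi\|$ is bounded below, and
\begin{equation}\label{eq:drift}
\int\Lambda\,d\nu\geq0.
\end{equation}

The increments of a bending with zero class define an anti-invariant element of $H^1(S;\R)$, taken modulo $[dx]$. The flow $g_t$ acts on it by parallel transport followed by multiplication by $e^{-t}$. Suppose that $\nu$-almost every bending had zero class. By (F4), the Birkhoff averages of $\Lambda$, computed along returns to a compact set, would have limit at most $\chi-1<0$ almost everywhere. This contradicts \eqref{eq:drift}.

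So the support of $\nu$ contains a point $\xi$ which has non-zero class and lies over a surface satisfying Proposition \ref{prop:typical}. Let $(M,[\Psi_*])$ be a balanced point in the closure of $B\xi$, and let $O_1\supset O_2\supset\cdots$ be a basis of open neighborhoods of it. Choose $c_i\in B$ with $c_i\xi\in O_i$. Then $\nu(c_i^{-1}O_i)>0$, so the set of times $t$ with $c_ig_t\xi_0\in O_i$ has positive upper density. The integer parts $n$ of these times therefore satisfy $\sum1/n=\infty$. For each such $n$ we have $bg_n\xi_0\in O_i$, where $b=c_ig_{t-n}$ has norm at most $e\|c_i\|$.

For each $i$, pick finitely many of these integers whose reciprocals sum to at least $1$. Take them larger than all those picked before, and so large that $\log n\geq e\|c_i\|$. Let $\sN$ be the set of all integers picked.
\end{proof}

\section{Counting closed geodesics}\label{sect:counting}

Work in a chart of $\sP_k$ or $\sS_k$ given by a triangulation. Describe a unit tangent vector by its triangle, its barycentric coordinates, and its angle with a chosen side. All unit tangent bundles in the chart are then described by one compact metric space. We measure the distance between probability measures on this space by testing against $1$-Lipschitz functions bounded by $1$. A closed geodesic on $P$ is {\em $r$-uniform} if its normalized length measure is at distance less than $r$ from the normalized Liouville measure of $P$.

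\begin{theorem}\label{thm:local}
Let $P_0$ and $N$ be as in Proposition \ref{prop:dense}. Let $P_s$ be a smooth path through $P_0$, defined for $s$ near $0$, along which some angle has non-zero derivative at $s=0$. Let $\epsilon>0$. Then there are $s_j\to0$ and $L_j\to\infty$ such that $P_{s_j}$ has more than $L_j^2/(\log L_j)^{1+\epsilon}$ stable closed geodesics which are $7/N$-uniform, lie in distinct families, and have length less than $L_j$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:local}]
Countably many charts cover the space, so we may work in one. Let $\sO_j$ be the set of $P$ with the following property: for some $L>j$, there are more than $L^2/(\log L)^{1+1/j}$ stable $1/j$-uniform closed geodesics on $P$, in distinct families and of length less than $L$. Stable closed geodesics persist and vary continuously, so $\sO_j$ is open. By Proposition \ref{prop:dense}, every non-empty open set contains a suitable $P_0$ with $N>7j$. The angles of $P_0$ can be varied smoothly, as in \S\ref{sect:dense}. So $\sO_j$ is dense by Theorem \ref{thm:local}. Every $P\in\bigcap_j\sO_j$ has the stated properties.
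\end{proof}

\subsection{Persistence of triangulations}

\begin{lemma}\label{lem:persist}
Let $X_s$, $s\in[0,1]$, be a continuous family of Euclidean cone metrics on a closed surface with a fixed set of cone points. Let $z_s$ be their developing maps, and let $\tau$ be a geodesic triangulation of $X_0$ with vertices at the cone points. Suppose that every $z_s$ sends the vertices of every lifted triangle of $\tau$ to a non-degenerate, positively oriented triple. Then $\tau$ is isotopic to a geodesic triangulation of each $X_s$.
\end{lemma}
\begin{proof}
Glue the plane triangles spanned by these triples according to $\tau$. This gives a second continuous family $X'_s$, with $X'_0=X_0$. Consider the set of $s$ for which there is an isometry $X_s\to X_s'$ isotopic to the identity relative to the cone points. It is closed by the Arzel\`a--Ascoli theorem. It is open because a geodesic triangulation survives small changes of the metric, with its triangles given by the developing map. So it is all of $[0,1]$.
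\end{proof}

\subsection{Returning from the limit}
Let $Q_0$ be the half-unfolding of $P_0$. Pull the metric of $P_s$ back to a cone metric $X_s$ on $Q_0$. We call the lifts of the triangles of $P_s$ the {\em small} triangles, and identify the different $X_s$ by maps which are affine on them.

\begin{proposition}\label{prop:direction}
For almost every $\theta$ there are a set $\sN\subset\N$ with $\sum_{n\in\sN}1/n=\infty$ and a constant $c$ with the following property. For each large $n\in\sN$ there is an $s_n$ in the finite set
$$I_n=\{\pm e^{-j/\log n}\ :\ j\in\Z,\ \ n\log n\leq j\leq4n\log n\}$$
such that $P_{s_n}$ has a stable $7/N$-uniform closed geodesic of length less than $(\log n)^ce^n$. Moreover, a lift of its homotopy class to $\rho_\theta Q_0$ has a non-zero holonomy vector, which makes an angle less than $(\log n)^ce^{-2n}$ with the horizontal.
\end{proposition}

\begin{proof}
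Choose $\theta$ so that $Q=\rho_\theta Q_0$ satisfies (F3), and so that the horizontal flow on its double cover $S$ satisfies (F5). Let $z_s$ be developing maps of $X_s$, with $z_0=x+iy$ that of $Q$. The bending $\Psi=\frac d{ds}\im z_s|_{s=0}$ has a non-zero residue. Take $\Psi_*$, $\sN$ and $b_n$ from Theorem \ref{thm:reach}, and take $\delta$ and $\gamma$ from Proposition \ref{prop:closing}.

Put $T=e^n$. We write $O^*$ for a bound which holds up to a fixed power of $\log n$. The map $b=b_ng_n$ has the form
$$b(x,y)=(\kappa x,\ \kappa'x+y/\kappa),\qquad \kappa,\kappa'=O^*(T^{-1}),\quad 1/\kappa=O^*(T).$$
For large $n\in\sN$ the surface $bQ$ is close to $M$. So $\tau$ gives a triangulation of $bQ$, and hence of $Q$. Fix a finite edge-connected union $D$ of lifted triangles of $\tau$. Take it large enough that it contains a fundamental domain, that it contains a neighborhood of the path from Proposition \ref{prop:closing}, and that $\Psi_*$ is not an affine function of the horizontal coordinate on it. Fix a vertex $v$ of $D$, at which we make all developing maps and bendings vanish. On $Q$, the edges of $D$ satisfy
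\begin{equation}\label{eq:edges}
\Delta x=O^*(T),\qquad\Delta y=O^*(T^{-1}).
\end{equation}

\smallskip\noindent{\em The parameter.}
Normalize $z_s$ so that a side of a small triangle at $v$ which overlaps $D$ keeps its direction. By \eqref{eq:edges}, $\Psi=O^*(T^2)$ at the vertices of $D$. Convergence in $\PE$ gives real numbers $s_n$ and $a_n$ such that, at every vertex,
\begin{equation}\label{eq:converge}
s_n\Psi_n/\kappa\to\delta\Psi_*,\qquad\text{where }\Psi_n=\Psi+a_nx.
\end{equation}
As a bending of $bQ$, the left side has residues $s_n/\kappa^2$ times those of $\Psi$. These stay bounded, so $s_n=O^*(T^{-2})$. The limit is not affine in the horizontal coordinate on $D$, so $s_n\Psi/\kappa$ stays away from zero there. This gives $1/s_n=O^*(T^3)$. Some vertex of $D$ has $|\kappa x|$ bounded below, and evaluating \eqref{eq:converge} there gives $s_na_n=O^*(T^{-1})$.

These statements remain true if $s_n$ is multiplied by a factor tending to $1$. So we may take $s_n\in I_n$. Replace $z_s$ by $e^{isa_n}z_s$, so that the derivative of $\im z_s$ at $0$ is $\Psi_n$.

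\smallskip\noindent{\em The error terms.}
Let $s$ lie between $0$ and $s_n$. Consider a small triangle joined to the one at $v$ by a chain of $O^*(T)$ adjacent small triangles. This includes all those met by edges of $D$. On it,
$$dz_s=e^{i\vartheta(s)}F_s\,dz_0.$$
Here $F_s$ is one of finitely many smooth families of real linear maps with $F_0=1$. The angle $\vartheta(s)$ is $sa_n$ plus a sum of $O^*(T)$ terms, taken from a finite list of smooth functions vanishing at $0$. Dots will denote derivatives at $0$. We have $s\dot\vartheta=O^*(T^{-1})$ and $\vartheta(s)=s\dot\vartheta+O^*(T^{-3})$. Therefore
\begin{equation}\label{eq:taylor}
e^{i\vartheta(s)}F_s=1+s(i\dot\vartheta+\dot F)-\tfrac12(s\dot\vartheta)^2+O^*(T^{-3})=1+O^*(T^{-1}).
\end{equation}
The quadratic term is a real scalar, so in the imaginary part it multiplies only $dy$. Integrate along edges of $D$ using \eqref{eq:edges}. At the vertices of $D$ we obtain
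$$\re z_s=x+O^*(1),\qquad\im z_s=y+s\Psi_n+O^*(T^{-2}).$$
Applying $b$ gives
\begin{equation}\label{eq:limit}
bz_s=bz_0+(0,\ s\Psi_n/\kappa)+O^*(T^{-1})=\Dev_{\delta s/s_n}+o(1),
\end{equation}
uniformly in $s$.

\smallskip\noindent{\em The closed geodesic.}
By \eqref{eq:limit} and Proposition \ref{prop:closing}(1), Lemma \ref{lem:persist} applies for large $n$. So $\tau$ is a geodesic triangulation of $X_{s_n}$. Proposition \ref{prop:closing}(3) is an open condition on the positions of the vertices of $D$. So the universal cover of $X_{s_n}$ contains a straight segment from a point to its image under $\gamma$, avoiding the vertices. Since $\gamma$ is null-homologous, its holonomy on $X_{s_n}$ is a translation, and the segment closes up smoothly.

The image in $P_{s_n}$ covers a closed geodesic, which is stable because the homology of a punctured sphere has no torsion. By \eqref{eq:limit}, the developed segment has length $O^*(T)$ and slope $O^*(T^{-2})$. The holonomy of $\gamma$ on $bQ$ converges to a non-zero horizontal vector. So its holonomy on $Q$ is non-zero and has slope $O^*(T^{-2})$.

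\smallskip\noindent{\em Uniformity.}
Transport the closed geodesic from $X_{s_n}$ to $Q$, and lift it to a closed curve on $S$. By \eqref{eq:taylor}, the directions along these curves converge uniformly to the horizontal. Let $\nu$ be a weak limit of their normalized length measures on $S$. The curves spend a fraction $O(r)$ of their time within distance $r$ of a cone point, so $\nu$ gives the cone points no mass. For a smooth function $\psi$ supported away from the cone points, the identity $\oint d\psi=0$ gives $\int\partial_x\psi\,d\nu=0$. So $\nu$ is invariant under the horizontal flow, and it is normalized area by the choice of $\theta$.

It follows that our geodesics equidistribute with respect to a measure on the unit tangent bundle of $P_0$ which is area times the uniform measure on $N$ equally spaced directions. This measure is within $2\pi/N$ of Liouville measure. So the geodesics are $7/N$-uniform for large $n$.
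\end{proof}

\subsection{The count}
\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $\epsilon'=\epsilon/4$. For large $n$ and $s\in I_n$, let $K(n,s)$ be the number of families on $P_s$ which contain a stable $7/N$-uniform closed geodesic of length less than $n^{\epsilon'}e^n$.

The homotopy class of such a family has a holonomy vector on $P_0$, defined up to multiplication by $N$-th roots of unity. If this vector is not zero, there are $N$ angles $\theta$ for which $\rho_\theta$ makes one of its determinations horizontal. Let $\Theta(n,s)$ be the set of angles within $n^{\epsilon'}e^{-2n}$ of one of these, for some family counted by $K(n,s)$. Its measure satisfies
$$|\Theta(n,s)|\leq2N\,n^{\epsilon'}e^{-2n}K(n,s).$$
By Proposition \ref{prop:direction}, almost every $\theta$ lies in $\bigcup_{s\in I_n}\Theta(n,s)$ for a set of $n$ whose reciprocals have infinite sum. Integrating over $\theta$ gives
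$$\sum_n\frac1n\sum_{s\in I_n}n^{\epsilon'}e^{-2n}K(n,s)=\infty.$$
The set $I_n$ has $O(n\log n)$ elements. If $K(n,s)\leq e^{2n}n^{-1-2\epsilon'}$ held for all large $n$ and all $s\in I_n$, the $n$-th term of this series would be $O(n^{-1-\epsilon'}\log n)$, and the series would converge. So for infinitely many $n$ there is an $s\in I_n$ with
$$K(n,s)>\frac{e^{2n}}{n^{1+2\epsilon'}}=\frac{L^2}{n^{1+\epsilon}}\geq\frac{L^2}{(\log L)^{1+\epsilon}},\qquad\text{where }L=n^{\epsilon'}e^n.$$
Since $|s|\leq e^{-n}$, this proves the theorem.
\end{proof}

\begin{thebibliography}{EMM}

\bibitem[AA]{AA} P. Apisa and J. Aygun, \emph{Components of strata of $k$-differentials and their orbit closures}, arXiv:2604.26177.

\bibitem[CE]{CE} J. Chaika and A. Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. \textbf{9} (2015).

\bibitem[EM]{EM} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001).

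\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

\bibitem[Fi]{Fi} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. \textbf{205} (2016).

\bibitem[Fo1]{Fo1} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

\bibitem[Fo2]{Fo2} G. Forni, \emph{Existence of a periodic orbit for billiards in polygons}, arXiv:2606.10102.

\bibitem[Ga]{Ga} G. Galperin, \emph{Convex polyhedra without simple closed geodesics}, Regul. Chaotic Dyn. \textbf{8} (2003).

\bibitem[Gu]{Gu} E. Gutkin, \emph{Billiard dynamics: an updated survey with the emphasis on open problems}, Chaos \textbf{22} (2012).

\bibitem[H1]{H1} W. P. Hooper, \emph{Lower bounds on growth rates of periodic billiard trajectories in some irrational polygons}, J. Mod. Dyn. \textbf{1} (2007).

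\bibitem[H2]{H2} W. P. Hooper, \emph{Periodic billiard paths in right triangles are unstable}, Geom. Dedicata \textbf{125} (2007).

\bibitem[H3]{H3} W. P. Hooper, \emph{Immersions and translation structures I: The space of structures on the pointed disk}, arXiv:1309.4795.

\bibitem[HS]{HS} W. P. Hooper and R. E. Schwartz, \emph{Billiards in nearly isosceles triangles}, J. Mod. Dyn. \textbf{3} (2009).

\bibitem[Ka]{Ka} A. Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. \textbf{111} (1987).

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986).

\bibitem[La]{La} E. Lanneau, \emph{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem[Ma1]{Ma1} H. Masur, \emph{Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential}, Holomorphic Functions and Moduli I, Springer, 1988.

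\bibitem[Ma2]{Ma2} H. Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems \textbf{10} (1990).

\bibitem[MW]{MW} M. Mirzakhani and A. Wright, \emph{Full-rank affine invariant submanifolds}, Duke Math. J. \textbf{167} (2018).

\bibitem[Sc]{Sc} R. E. Schwartz, \emph{Obtuse triangular billiards II: one hundred degrees worth of periodic trajectories}, Experiment. Math. \textbf{18} (2009).

\bibitem[Tb]{Tb} S. Troubetzkoy, \emph{Periodic billiard orbits in right triangles II}, arXiv:math/0505637.

\bibitem[Ty]{Ty} M. Troyanov, \emph{Les surfaces euclidiennes \`a singularit\'es coniques}, Enseign. Math. \textbf{32} (1986).

\bibitem[Ve]{Ve} W. A. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. \textbf{124} (1986).

\bibitem[VGS]{VGS} Ya. Vorobets, G. Galperin and A. Stepin, \emph{Periodic billiard trajectories in polygons: generating mechanisms}, Russian Math. Surveys \textbf{47} (1992).

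\bibitem[Wr]{Wr} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. \textbf{18} (2014).

\end{thebibliography}
\end{document}
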